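\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\Kh}{\mathcal{K}}
\newcommand{\Cs}{\mathrm{C}^{*}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rk}[1]{\widehat{#1}}

\newcounter{para}[section]
\renewcommand{\thepara}{\arabic{section}.\arabic{para}}
\newcommand{\pp}{\par\medskip\noindent\refstepcounter{para}\thepara\ }
\newenvironment{stm}[1]{\textsc{#1:}\ \itshape}{\par}
\newenvironment{pf}{\par\smallskip\noindent\textsc{Proof:}\ }{\hfill$\square$\par}

\begin{document}

\title[Comparison and $\Zh$-stability]{Comparison and $\Zh$-stability\\ of nowhere scattered $\Cs$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{section}{-1}

\begin{abstract}
We show that a separable nuclear $\Cs$-algebra absorbs the Jiang--Su algebra $\Zh$ if and only if it has no elementary subquotients and has $m$-comparison for some $m$. Simplicity, unitality and divisibility are not assumed. It even suffices that rank inequalities imply Cuntz subequivalence after one fixed amplification. In particular, the Toms--Winter conjecture, with strict comparison as its third condition, holds for nonsimple algebras.

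The new step is that an exact $\Cs$-algebra with these two properties is pure. Absorption then follows from a recent theorem of OpenAI.

We also construct a unital nuclear $\Cs$-algebra whose primitive quotients are all isomorphic to the CAR algebra, but which does not contain two orthogonal full elements. This answers the Global Glimm Problem in the negative.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
The regularity theory of nuclear $\Cs$-algebras links three properties of quite different kinds: finite nuclear dimension, absorption of the Jiang--Su algebra $\Zh$, and comparison of positive elements by their ranks. Toms and Winter conjectured that these coincide for separable, simple, nonelementary, nuclear algebras. In \cite{Win}, Winter derived $\Zh$-stability of a separable, simple, unital algebra of locally finite nuclear dimension from two conditions on its Cuntz semigroup, $m$-comparison and $\bar m$-almost divisibility, or from their tracial variants. He called the algebra $(m,\bar m)$-pure if both conditions hold, and pure if one can take $m=\bar m=0$.

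This theorem has since been improved in several directions. Antoine, Perera, Thiel and Vilalta proved that every $(m,\bar m)$-pure $\Cs$-algebra is pure \cite{APTV}. After the work in \cite{MS} and \cite{CETWW}, among others, the conjecture for simple algebras was settled in 2026, by OpenAI \cite{OAI1} and by Evington, Hua, Schafhauser, Seth, Tikuisis and White \cite{EHSSTW} in combination with work of Thiel \cite{Thi}.

The nonsimple problem goes back to Robert and Tikuisis \cite{RT}; see also \cite{APTV} and \cite[Section~22]{STW}. Here one assumes the algebra to be nowhere scattered, that is, to have no elementary subquotients. OpenAI showed that a separable nuclear algebra whose Cuntz semigroup is almost unperforated and fully almost divisible is $\Zh$-stable \cite{OAI1}, and that $\Zh$-stability is equivalent to finite nuclear dimension for separable, nuclear, nowhere scattered algebras \cite{OAI2}. Thiel showed that an exact algebra is pure if and only if it has strict comparison and the Global Glimm Property \cite{Thi}. The latter is still a divisibility condition: it asks for almost full square-zero elements in every hereditary subalgebra. To our knowledge it has remained open whether comparison alone suffices.

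Our main result, Theorem~\ref{main}, says that it does: a separable, nuclear, nowhere scattered $\Cs$-algebra with $m$-comparison for some $m$ is $\Zh$-stable. We need only a weaker condition, which we call amplified comparison: there is $N$ such that $x\le Ny$ in the Cuntz semigroup whenever the rank of $x$ is at most the rank of $y$ at every trace. Both hypotheses are necessary, so we obtain a characterization of $\Zh$-stability and the nonsimple Toms--Winter conjecture (Corollary~\ref{TW}). The substance of the paper is Theorem~\ref{pure}, by which exact, nowhere scattered algebras with amplified comparison are pure. For the last step, from pureness to absorption, we quote \cite{OAI1}.

One might try to remove the Global Glimm Property from Thiel's theorem by proving it for all nowhere scattered algebras. Whether this can be done is the Global Glimm Problem; see \cite{ER}, \cite{TV2} and the survey \cite{Vil}. Theorem~\ref{example} shows that it cannot, even for unital nuclear algebras with Hausdorff primitive ideal space. (If this space is also finite-dimensional, the answer is positive \cite{BK}.) Comparison must therefore be used in the construction of square-zero elements.

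The proof of Theorem~\ref{pure} has three parts. First we glue elements of small rank, given on open subsets of the primitive ideal space, with an arbitrarily small increase of rank at each step. This yields what Thiel calls the tracial Global Glimm Property, and makes his rank approximation theorem available. Second, we use the nonexactness of $\Cs(\mathbb F_2)$ to perturb elements so that they vanish in no primitive quotient. This idea is taken from \cite{OAI3}, where it is used to prove that exact weakly purely infinite algebras are purely infinite; the first part allows us to apply it in the presence of traces. Third, we remove the amplification by a packing argument. Under $m$-comparison, this last part could also be treated by the methods of \cite[Section~3]{RT} and \cite[Section~6]{APTV}.

Section~\ref{sec-prelim} fixes notation and states the results we quote. The three parts of the proof occupy Sections~\ref{sec-small}, \ref{sec-glimm} and \ref{sec-pack}. Section~\ref{sec-example} contains the counterexample and can be read on its own. Section~\ref{sec-main} assembles the main result and its corollaries.

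\section{Preliminaries}\label{sec-prelim}

\noindent
We collect here what we need about Cuntz semigroups, traces and primitive ideals, and we introduce amplified comparison.

\pp\label{cu}\textsc{Notation:}
The Cuntz semigroup $\Cu(A)$ consists of the Cuntz classes $[a]$ of positive elements of $A\otimes\Kh$. We write $\ll$ for compact containment, $\infty y=\sup_n ny$, and $\her(a)$ for the hereditary subalgebra generated by $a$. We have $[a]=\sup_{\epsilon>0}[(a-\epsilon)_+]$ and $[(a-\epsilon)_+]\ll[a]$. Addition preserves $\ll$ and increasing suprema. Thus, if $x\ll y+z$, then $x\ll y'+z$ for some $y'\ll y$. The following facts are standard; see \cite{APT} and \cite{Rob2}.
\begin{itemize}
\item[(a)] If $[a]\le[b]$ and $\epsilon>0$, then $(a-\epsilon)_+=v^*v$ for some $v$ with $vv^*\in\her(b)$. Hence, if $k[a]\le[b]$, there is a completely positive contractive (c.p.c.) order zero map $\varphi\colon M_k\to\her(b)$ with $[\varphi(e_{11})]=[(a-\epsilon)_+]$.
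\item[(b)] If $h$ is self-adjoint, $b$ is positive and $h\le b$, then $[h_+]\le[b]$. Here $h$ may lie in the unitization.
\item[(O5)] If $x+y\le z$, $x'\ll x$ and $y'\ll y$, there is $d$ with $x'+d\le z\le x+d$ and $y'\le d$.
\item[(O6)] If $x'\ll x\le y+z$, there are $y_1\le x,y$ and $z_1\le x,z$ with $x'\le y_1+z_1$.
\end{itemize}
We use the structure theorem and the functional calculus for order zero maps \cite{WZ}, and the fact that c.p.c.\ order zero maps on $M_k$ lift along quotient maps.

\pp\label{traces}\textsc{Notation:}
We write $T(A)$ for the cone of all lower semicontinuous traces $A_+\to[0,\infty]$, extended to $A\otimes\Kh$ without normalization. The rank of $x=[a]$ is the function
\[
\rk x(\tau)=d_\tau(a)=\lim_{n}\tau(a^{1/n}),\qquad\tau\in T(A).
\]
Inequalities between ranks are meant on all of $T(A)$. If $A$ is exact, every functional on $\Cu(A)$ is of the form $d_\tau$, by Haagerup's theorem; see \cite[Section~4]{ERS}.

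\pp\label{prim}\textsc{Notation:}
We identify $\Prim(A)$ with $\Prim(A\otimes\Kh)$; compact sets need not be Hausdorff. The function $P\mapsto\|a+P\|$ is lower semicontinuous, and $\{P:\|a+P\|\ge\epsilon\}$ is compact for $\epsilon>0$. Let $\supp a=\{P:a\notin P\}$. For positive $a$ this open set depends only on $[a]$, and $x\le\infty y$ if and only if $\supp x\subset\supp y$.

We say that an element, or a Cuntz class, is \emph{full on} $C\subset\Prim(A)$ if its support contains $C$. If $C$ is compact and $a$ is full on $C$, then $\inf_{P\in C}\|a+P\|>0$. Hence fullness on a compact set is an open condition, and it passes from a positive $a$ to $(a-\epsilon)_+$ for small $\epsilon$.

\pp\label{glimm}
A $\Cs$-algebra $A$ is \emph{nowhere scattered} if no ideal of a quotient of $A$ is a nonzero elementary algebra. Equivalently, no hereditary subalgebra of $A\otimes\Kh$ has a finite-dimensional irreducible representation \cite{TV1}. In this case Glimm's lemma \cite[Proposition~3.10]{RR} provides, for $a\ge0$, $P\in\supp a$ and $k\ge1$, a c.p.c.\ order zero map $\varphi\colon M_k\to\her(a)$ with $\|\varphi(e_{11})+P\|=1$.

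The algebra $A$ has the \emph{Global Glimm Property} if, for every $a\in(A\otimes\Kh)_+$ and every compact $C\subset\supp a$, there is a square-zero element of $\her(a)$ which is full on $C$. By iteration, for $x'\ll x$ and $k\ge1$ there is then $y$ with $ky\le x$ and $x'\le\infty y$. See \cite[Theorem~3.6]{TV2} for the equivalence with other formulations.

\pp\begin{stm}{Definition}
Let $A$ be a $\Cs$-algebra.
\begin{itemize}
\item[(i)] $A$ has $m$-comparison if $x\le y_0+\dots+y_m$ in $\Cu(A)$ whenever there is $j$ with $(j+1)x\le jy_i$ for all $i$. Strict comparison is $0$-comparison.
\item[(ii)] $A$ is $n$-almost divisible if for $x'\ll x$ and $k\ge1$ there is $y$ with $ky\le x$ and $x'\le(k+1)(n+1)y$. It is pure if it has strict comparison and is $0$-almost divisible.
\item[(iii)] $A$ has strict comparison by traces if $x\le y$ whenever $\rk x\le\gamma\rk y$ for some $0<\gamma<1$.
\item[(iv)] $A$ has $N$-amplified comparison if $x\le Ny$ whenever $\rk x\le\rk y$. It has amplified comparison if this holds for some integer $N\ge1$.
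\end{itemize}
\end{stm}

\smallskip
Item (i) is Robert's version \cite{Rob1} of the notion in \cite{Win}. For exact algebras, strict comparison and strict comparison by traces agree \cite[Proposition~6.2]{ERS}. Strict comparison by traces clearly implies $2$-amplified comparison.

\pp\label{mcomp}\begin{stm}{Proposition}
An exact $\Cs$-algebra with $m$-comparison has $2(m+1)$-amplified comparison.
\end{stm}
\begin{pf}
Let $\rk x\le\rk y$ and $x'\ll x$. By exactness, $\lambda(x)\le\lambda(y)$ for every functional $\lambda$. By \cite[Proposition~2.2.6]{Rob2} there are $k,l\ge1$ with $k/l>2/3$ and $kx'\le ly$. Then $4kx'\le(4k-1)\cdot2y$, and $m$-comparison gives $x'\le2(m+1)y$. Take the supremum over $x'$.
\end{pf}

\pp\label{reduce}\textsc{Remark:}
Let $x=[a]$ and $D=\her(a)\subset A\otimes\Kh$. Then $\Cu(D)$ is the ideal $\{y:y\le\infty x\}$ of $\Cu(A)$, and $\Prim(D)=\supp x$. Traces restrict to $D$, so a rank inequality which holds on $T(D)$ holds on $T(A)$. In particular $N$-amplified comparison passes to $D$, as do exactness and being nowhere scattered.

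When proving a statement about $x$, we may therefore assume that $a$ is a strictly positive element of $A$. Then $\rk x(\tau)=\|\tau\|$. A homogeneous inequality whose right-hand side contains a positive multiple of $\rk x$ now needs to be checked only on tracial states.

\pp\label{components}
The next lemma is well known; compare \cite{RT}.

\smallskip\noindent\begin{stm}{Lemma}
If $p'\ll p\le N[g]$ in $\Cu(A)$, there is $c\in\her(g)_+$ with $[c]\le Np$ and $p'\ll N[c]$.
\end{stm}
\begin{pf}
Write $p=[b]$ and choose $\epsilon$ with $p'\ll[(b-\epsilon)_+]$. By \ref{cu}(a), we have $(b-\epsilon)_+=\sum_{i=1}^Nw_i^*w_i$ with $w_iw_i^*\in\her(g)$. Put $c=\sum_iw_iw_i^*$. Each $[w_iw_i^*]=[w_i^*w_i]$ lies below both $p$ and $[c]$, which gives the two inequalities.
\end{pf}

\pp\label{CP}
We also need a fact which is essentially due to Cuntz and Pedersen \cite{CP}.

\smallskip\noindent\begin{stm}{Lemma}
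Let $0<r<r'$, and let $h\in M_n(A)_+$ satisfy $\tau(h)\le r$ for all tracial states $\tau$ on $A$. Then there is a positive contraction $q\in A$ with $r'\tau(q)=\tau(h)$ for all $\tau\in T(A)$.
\end{stm}
\begin{pf}
Replacing $h$ by the sum of its diagonal entries, we may assume $h\in A$. For $b,c\in A_+$ write $b\approx c$ if $b=\sum w_i^*w_i$ and $c=\sum w_iw_i^*$ for finitely many $w_i\in A$. By the Riesz decomposition property \cite[Proposition~1.4.10]{Ped}, this is an equivalence relation, and $b_1+b_2\approx c$ implies $c=c_1+c_2$ with $b_i\approx c_i$. It suffices to find $c\approx h$ with $\|c\|<r'$.

If there is none, the convex set $\{c:c\approx h\}$ is disjoint from the open convex set $\{b\in A_{\mathrm{sa}}:\|b_+\|<r'\}$. Separating them, we obtain a state $\rho$ with $\rho(c)\ge r'$ for all $c\approx h$. The function $\tau(b)=\inf\{\rho(c):c\approx b\}$ on $A_+$ is additive, homogeneous, tracial and dominated by $\rho$. It is thus a trace of norm at most one with $\tau(h)\ge r'$, a contradiction.
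\end{pf}

\pp\label{quoted}
The following three results will be used without proof.

\smallskip\noindent\begin{stm}{Theorem}
Let $A$ be a $\Cs$-algebra.
\begin{itemize}
\item[(i)] {\rm(Thiel \cite[Theorem~4.2]{Thi})} Suppose that for all $x'\ll x$ in $\Cu(A)$ there is $y$ with $2\rk y\le\rk x$ and $x'\le\infty y$. Then for all $x'\ll x$ and $k\ge2$ there is $y$ with $k\rk y\le\rk x$ and $\rk{x'}\le(k+1)\rk y$.
\item[(ii)] {\rm(Antoine--Perera--Thiel--Vilalta \cite[Theorem~5.7]{APTV})} If $A$ has $m$-comparison and is $n$-almost divisible for some $m$ and $n$, then $A$ is pure.
\item[(iii)] {\rm(OpenAI \cite[Section~1.2]{OAI1})} Suppose that $A$ is separable and nuclear, has strict comparison, and that for all $x\in\Cu(A)$ and $k\ge1$ there is $u$ with $ku\le x\le(k+1)u$. Then $A\cong A\otimes\Zh$.
\end{itemize}
\end{stm}

\section{Full elements of small rank}\label{sec-small}

\noindent
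Glimm's lemma gives elements of small rank near each primitive ideal. We cannot simply add finitely many of them, since their number grows as their ranks shrink. Instead we add one at a time, and use comparison to place most of the new element inside the old one.

\pp\label{glue}\begin{stm}{Lemma}
Let $A$ have $N$-amplified comparison, and let $x$ be the class of a strictly positive element of $A$. Let $0<r<r'$, let $k\ge16N/r$ be an integer, let $\varphi\colon M_k\to A$ be a c.p.c.\ order zero map, and put $f=\varphi(e_{11})$. Suppose that $y\in\Cu(A)$ is full on a compact set $C$ and that $\rk y\le r\rk x$.

Then there is $z\in\Cu(A)$ which is full on $C\cup\supp(f-\frac34)_+$ and satisfies $\rk z\le r'\rk x$.
\end{stm}
\begin{pf}
Choose a positive contraction $e\in M_n(A)$ and $0<\delta<1$ such that $[e]\le y$ and $(e-\delta)_+$ is full on $C$. Choose $J$ with
\begin{equation}\label{eqJ}
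2^{J+1}(r'-r)>r'.
\end{equation}
For $0\le j\le J+1$, let $g_j$ be the image of $e$ under the function which is $0$ on $[0,2^{-j-1}\delta]$, is $1$ on $[2^{-j}\delta,1]$, and is linear in between. Then $g_0$ is full on $C$, we have $g_{j+1}g_j=g_j$, and $\tau(g_j)\le r$ for all tracial states $\tau$.

\emph{Step 1: splitting $f$ at each level.} By Lemma~\ref{CP} there are positive contractions $q_j\in A$ with $r'\tau(q_j)=\tau(g_j)$ for all $\tau\in T(A)$. Put $v_i=\varphi^{1/2}(e_{i1})$, so that $v_i^*v_i=f$ and $\sum_iv_iv_i^*\le1$, and set
\[
f_j=\frac1k\sum_{i=1}^kv_i^*q_jv_i,\qquad\text{so that}\qquad f-f_j=\frac1k\sum_{i=1}^kv_i^*(1-q_j)v_i\ge0.
\]
Define
\[
u=[(f-\tfrac12)_+],\qquad y_j=[(f_j-\tfrac14)_+],\qquad s_j=[(f-f_j-\tfrac14)_+].
\]
By \ref{cu}(b) we have $u\le y_j+s_j$ for every $j$. For all $\tau\in T(A)$,
\begin{equation}\label{eqy}
\rk{y_j}(\tau)\le4\tau(f_j)\le\frac{4}{k}\tau(q_j)=\frac{4}{kr'}\tau(g_j)\le d_\tau(g_j).
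\end{equation}
For tracial states $\tau$ we also have
\begin{equation}\label{eqs}
\rk{s_j}(\tau)\le4\tau(f-f_j)\le\frac4k\bigl(1-\tau(q_j)\bigr)=\frac{4}{kr'}\bigl(r'-\tau(g_j)\bigr).
\end{equation}

\emph{Step 2: distributing $f$ over the levels.} Let $u'=[(f-\frac34)_+]\ll u$. We claim that there are $p_0,\dots,p_{J+1}\in\Cu(A)$ with
\begin{equation}\label{eqp}
u'\ll\sum_{j=0}^{J+1}p_j,\qquad p_j\le y_j\ \ (j\le J),\qquad p_j\le s_{j-1}\ \ (j\ge1).
\end{equation}
Put $u_0=u$. Suppose that $u'\ll p_0+\dots+p_{j-1}+u_j$ with $u_j\le u$, and choose $u_j'\ll u_j$ for which this relation persists. Since $u_j\le y_j+s_j$, (O6) gives $p_j\le u_j,y_j$ and $u_{j+1}\le u_j,s_j$ with $u_j'\le p_j+u_{j+1}$. After the step $j=J$, put $p_{J+1}=u_{J+1}$. This proves the claim.

Choose $p_j'\ll p_j$ with $u'\le\sum_jp_j'$. For $j\le J$, amplified comparison and \eqref{eqy} give $p_j\le N[g_j]$. Lemma~\ref{components} provides $c_j\in\her(g_j)_+$ with $[c_j]\le Np_j$ and $p_j'\le N[c_j]$. Set
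\[
z=[g_0+c_0+\dots+c_J]+p_{J+1}.
\]
Then $z$ is full on $C\cup\supp u'$. Since $g_0+c_0+\dots+c_j\in\her(g_j)$, we have
\begin{equation}\label{eqz}
z\le[g_j]+N(p_{j+1}+\dots+p_{J+1})\qquad\text{for every }0\le j\le J.
\end{equation}

\emph{Step 3: the rank of $z$.} By \ref{reduce} it suffices to show $\rk z(\tau)\le r'$ for a tracial state $\tau$. Put $\Delta_j=r'-\tau(g_j)$, so that $r'-r\le\Delta_j\le r'$. Let $l\in\{0,\dots,J+1\}$ maximize $2^l\Delta_l$. By \eqref{eqJ} we have $l\ge1$, and by maximality
\[
\sum_{i=l-1}^J\Delta_i\le\sum_{i\ge l-1}2^{l-i}\Delta_l=4\Delta_l.
\]
Apply \eqref{eqz} with $j=l-1$. Using $d_\tau(g_{l-1})\le\tau(g_l)$, \eqref{eqp} and \eqref{eqs}, we obtain
\[
\rk z(\tau)\le r'-\Delta_l+\frac{4N}{kr'}\sum_{i=l-1}^J\Delta_i\le r'-\Delta_l+\frac{16N}{kr'}\Delta_l\le r'.
\]
\end{pf}

\pp\label{small}\begin{stm}{Proposition}
Let $A$ be nowhere scattered with amplified comparison. Let $x\in\Cu(A)$, let $C\subset\supp x$ be compact, and let $r>0$. Then there is $y\in\Cu(A)$ which is full on $C$ and satisfies $\rk y\le r\rk x$.
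\end{stm}
\begin{pf}
We may assume that $x$ is the class of a strictly positive element of $A$. Let $N$ be the comparison constant and fix $k\ge32N/r$. By Glimm's lemma and compactness, there are c.p.c.\ order zero maps $\varphi_1,\dots,\varphi_n\colon M_k\to A$ such that the compact sets
\[
C_i=\{P:\|\varphi_i(e_{11})+P\|\ge\tfrac78\}
\]
cover $C$. Choose $r/2=r_0<r_1<\dots<r_n=r$. Starting from $y_0=0$, Lemma~\ref{glue} successively gives $y_i$ which is full on $C_1\cup\dots\cup C_i$ and satisfies $\rk{y_i}\le r_i\rk x$. Take $y=y_n$.
\end{pf}

\pp\label{dense}\begin{stm}{Corollary}
Let $A$ be nowhere scattered with amplified comparison. For $x'\ll x$ in $\Cu(A)$ and $0<\alpha<\beta$ there is $y\in\Cu(A)$ with $\alpha\rk{x'}\le\rk y\le\beta\rk x$.
\end{stm}
\begin{pf}
Since $\supp x'$ lies in a compact subset of $\supp x$, Proposition~\ref{small} verifies the hypothesis of Theorem~\ref{quoted}(i). Apply that theorem to $lx'\ll lx$ and $k$, where $k\ge2$ and $l$ are integers with $\alpha\le l/(k+1)$ and $l/k\le\beta$.
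\end{pf}

\section{Exactness and square-zero elements}\label{sec-glimm}

\noindent
Proposition~\ref{small} provides order zero maps from arbitrarily large matrix algebras, all of them full on one fixed neighbourhood of a given primitive ideal. We use them to move elements into general position. The role played by exactness is adapted from \cite{OAI3}.

\pp\label{avoid}\begin{stm}{Lemma}
Let $A$ be exact, $b\in A$ and $\epsilon>0$. There are $n\ge1$ and $Z\in M_n$ with $\|Z\|\le\epsilon$ such that no $*$-homomorphism $\Cs(b)\to M_n$ sends $b$ to $Z$.
\end{stm}
\begin{pf}
Suppose not. Adjoin a unit to $\Cs(b)$ and consider the unitaries
\[
U=\exp(2\pi i\epsilon^{-1}\operatorname{Re}b),\qquad V=\exp(2\pi i\epsilon^{-1}\operatorname{Im}b).
\]
Any two unitaries in $M_n$ are of the form $\exp(2\pi ih_1)$ and $\exp(2\pi ih_2)$, with $h_1,h_2$ self-adjoint of norm at most $1/2$. They are the images of $U$ and $V$ under the unital extension of the $*$-homomorphism which sends $b$ to $\epsilon(h_1+ih_2)$. Hence every finite-dimensional representation of the full group algebra $\Cs(\mathbb F_2)$ factors through the canonical map $\Cs(\mathbb F_2)\to\Cs(U,V)$. Since $\Cs(\mathbb F_2)$ is residually finite-dimensional \cite{Choi}, this map is injective. But $\Cs(\mathbb F_2)$ is not exact \cite{Was}, whereas exactness passes to unitizations and subalgebras.
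\end{pf}

\pp\label{perturb}\begin{stm}{Lemma}
Let $A$ be exact and nowhere scattered with amplified comparison. Let $e\in A_+$ and $P\in\supp e$. Then $P$ has a compact neighbourhood $C$ with the following property: for all $b\in A$ and $\epsilon>0$ there is $s\in\her(e)$ such that $\|s\|\le\epsilon$ and $b+s$ is full on $C$.
\end{stm}
\begin{pf}
Let $N$ be the comparison constant. By Glimm's lemma there is $t\in\Cu(A)$ with $Nt\le[e]$ and $P\in\supp t$. Let $C\subset\supp t$ be a compact neighbourhood of $P$.

Given $b$ and $\epsilon$, take $Z\in M_n$ as in Lemma~\ref{avoid} for the element $-b$. By Proposition~\ref{small} there is $y$, full on $C$, with $n\rk y\le\rk t$. Then $ny\le Nt\le[e]$. By \ref{cu}(a), \ref{prim} and functional calculus, there is a c.p.c.\ order zero map $\varphi\colon M_n\to\her(e)$ with $\|\varphi(1)+Q\|=1$ for all $Q\in C$. Put $s=\varphi(Z)$.

Suppose that $b+s\in Q$ for some $Q\in C$, and let $\pi\colon A\to A/Q$ be the quotient map. The algebra $\Cs(\pi\varphi(M_n))$ is isomorphic to $C_0(\Sigma,M_n)$, where $\Sigma$ is the nonzero spectrum of $\pi\varphi(1)$, and $1\in\Sigma$. This algebra contains $\pi(-b)=\pi\varphi(Z)$. Evaluation at $1$ thus gives a $*$-homomorphism $\Cs(b)\to M_n$ which sends $-b$ to $Z$, a contradiction.
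\end{pf}

\pp\label{centre}
The next lemma uses neither exactness nor comparison.

\smallskip\noindent\begin{stm}{Lemma}
Let $C\subset\Prim(A)$ be compact. Suppose that there is a self-adjoint $h\in A$ such that $\pi(h)$ is not a scalar for any irreducible representation $\pi$ with kernel in $C$. Then $A$ contains two orthogonal positive elements which are full on $C$.
\end{stm}
\begin{pf}
Let $\pi$ be irreducible with kernel $P\in C$. Choose $\theta$ strictly between the smallest and largest spectral values of $\pi(h)$. By irreducibility there is $x\in(h-\theta)_+A(\theta-h)_+$ with $\|x+P\|>1$. By compactness we obtain $\theta_1\le\dots\le\theta_n$ and
\[
x_j\in(h-\theta_j)_+A(\theta_j-h)_+
\]
such that for each $P\in C$ some $x_j$ satisfies $\|x_j+P\|>1$. Note that $x_ix_j=0$ whenever $i\le j$. Take $R>\sum_j\|x_j\|^2$ and put
\[
g=\sum_jx_jx_j^*-R\sum_jx_j^*x_j.
\]

Let $\pi$ be irreducible with kernel in $C$. There are $j$ and a unit vector $\xi$ with $\|\pi(x_j)\xi\|>1$, and then $\langle\pi(g)\xi,\xi\rangle<0$. Next let $l$ be the largest index with $\pi(x_l)\ne0$, and let $\zeta\neq0$ be in the range of $\pi(x_l)$. Then $\pi(x_i)\zeta=0$ for all $i$, so
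\[
\langle\pi(g)\zeta,\zeta\rangle\ge\|\pi(x_l)^*\zeta\|^2>0.
\]
Thus $g_+$ and $g_-$ are both full on $C$.
\end{pf}

\pp\label{GGP}\begin{stm}{Theorem}
An exact, nowhere scattered $\Cs$-algebra with amplified comparison has the Global Glimm Property.
\end{stm}
\begin{pf}
By \ref{reduce} it suffices to find, for a compact set $C\subset\Prim(A)$, a square-zero element of $A$ which is full on $C$.

Call a contraction $w\in A$ \emph{normalized at $P$} if $w^*we=e$ for some positive $e\notin P$. Any element outside $P$ becomes normalized at $P$ when multiplied on the right by a suitable function of its absolute value. This operation preserves being square-zero, and it preserves every set of the form $\overline{yAz}$ with $y,z\ge0$. If $w$ is normalized at $P$, then Lemma~\ref{perturb}, applied to $e$, gives a compact neighbourhood $C_P$ of $P$ such that
\begin{itemize}
\item[$(*)$] for every $b\in A$ there are arbitrarily small $s\in A$ such that $w^*ws=s=sw^*w$ and $b+s$ is full on $C_P$.
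\end{itemize}

First we find an element $h$ as in Lemma~\ref{centre}. For $P\in C$, Glimm's lemma gives $w$, normalized at $P$, with $w^2=0$. Let $G_P$ be the set of self-adjoint $h\in A$ such that $w^*hw^*w$ is full on $C_P$. This set is open by \ref{prim}. It is dense in $A_{\mathrm{sa}}$ by $(*)$, because for $s$ as in $(*)$ we have
\[
w^*(h+ws+s^*w^*)w^*w=w^*hw^*w+s.
\]
If $\pi(h)$ is a scalar, then $\pi(w^*hw^*w)=0$. So elements of $G_P$ are not scalar in any irreducible representation with kernel in $C_P$. Finitely many of the $C_P$ cover $C$, and the corresponding sets $G_P$ have a common element. Lemma~\ref{centre} now gives orthogonal positive elements $y,z$ which are full on $C$.

Every element of $X=\overline{yAz}$ has square zero. For $P\in C$, primeness of $P$ gives a new element $w\in X$ which is normalized at $P$, with an associated neighbourhood $C_P$. The set of those $v\in X$ which are full on $C_P$ is open. It is also dense in $X$: for $s$ as in $(*)$ we have $ws\in X$ and $w^*(v+ws)=w^*v+s$. Intersecting finitely many of these sets, we find an element of $X$ which is full on $C$.
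\end{pf}

\section{Removing the amplification}\label{sec-pack}

\noindent
To get rid of the constant $N$, we show that every $y\in\Cu(A)$ dominates $N$ copies of an element whose rank is a fixed fraction of that of $y$, up to a cutdown. This is easy at a single trace. We combine the solutions for single traces by shrinking each of them and placing it in the complement of its predecessors.

\pp\label{count}\begin{stm}{Lemma}
If $t'\ll t$ and $kt\le d+z$ in $\Cu(A)$, then there is $s\le t$ with $ks\le d$ and $t'\ll s+kz$.
\end{stm}
\begin{pf}
Let $d=[a_1]$ and $z=[a_2]$. By \ref{cu}(a) there are a positive element $b$ with $t'\ll[b]\le t$, and rows $v$ and $w=(w_1,\dots,w_k)$ over $A\otimes\Kh$, such that
\[
v^*v+w^*w=b\otimes1_k,\qquad vv^*\in\her(a_1),\qquad ww^*\in\her(a_2).
\]
Put $h=k\sum_iw_i^*w_i$, so that $[h]\le kz$. A positive $k\times k$ matrix is at most $k$ times its diagonal, so $w^*w\le h\otimes1_k$. Therefore $(b-h)\otimes1_k\le v^*v$. By \ref{cu}(b), the class $s=[(b-h)_+]$ satisfies $ks\le d$ and $s\le t$. Finally, $b\le(b-h)_++h$ gives $[b]\le s+kz$.
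\end{pf}

\pp\label{local}\begin{stm}{Lemma}
Let $A$ be nowhere scattered, let $c'\ll c$ in $\Cu(A)$, and let $k\ge1$ and $\epsilon>0$. There are $t_i'\ll t_i$ in $\Cu(A)$, $i=1,\dots,n$, with $kt_i\le c$, such that the functions
\[
\alpha'=\frac kn\sum_{i=1}^n\rk{t_i'},\qquad\alpha=\frac kn\sum_{i=1}^n\rk{t_i}
\]
satisfy $\rk{c'}\le\alpha'+\epsilon\rk c$ and $\alpha\le\alpha'+\epsilon\rk c$.
\end{stm}
\begin{pf}
Assume that $c$ is the class of a strictly positive element of $A$. By functional calculus there is a positive contraction $g\in A$ with $\rk{c'}(\tau)\le\tau(g)$ for all $\tau$. Let $T$ be the compact convex set of traces on $A$ of norm at most one.

Let $0\ne\tau\in T$. Since $A$ has no finite-dimensional irreducible representations, $\pi_\tau(A)''$ is of type $\mathrm{II}_1$ and contains $M_k$ unitally. By Kaplansky's density theorem, $\pi_\tau(A)''$ is a quotient of the $\Cs$-algebra of bounded $\|\cdot\|_{2,\tau}$-Cauchy sequences in $A$. Lifting the copy of $M_k$, we find a c.p.c.\ order zero map $\varphi\colon M_k\to A$ with $\tau(\varphi(1))>\tau(g)-\epsilon/2$. For $\tau=0$ this inequality holds trivially.

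By compactness, finitely many maps $\varphi$ suffice for all $\tau\in T$. By separation in Euclidean space, some convex combination of the resulting affine functions $\tau\mapsto\tau(\varphi(1))-\tau(g)+\epsilon/2$ is strictly positive on $T$. We may take its coefficients to be rational. Allowing repetitions, we obtain $\varphi_1,\dots,\varphi_p$ such that the elements $f_j=\varphi_j(e_{11})$ satisfy
\[
\frac kp\sum_{j=1}^p\tau(f_j)>\tau(g)-\frac\epsilon2\qquad(\tau\in T).
\]

Take an integer $R\ge2/\epsilon$, and let the pairs $t_i'\ll t_i$ be the $n=pR$ pairs
\[
[(f_j-\tfrac lR)_+]\ll[(f_j-\tfrac{l-1}R)_+],\qquad1\le j\le p,\quad1\le l\le R.
\]
Let $\tau$ be a tracial state. Then $kd_\tau(f_j)\le1$ and
\[
\frac1R\sum_{l=1}^Rd_\tau\bigl((f_j-\tfrac lR)_+\bigr)\ge\tau(f_j)-\frac1Rd_\tau(f_j).
\]
Hence $\alpha'(\tau)\ge\tau(g)-\epsilon$. The difference $\alpha(\tau)-\alpha'(\tau)$ telescopes and is at most $1/R$.
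\end{pf}

\pp\label{pack}\begin{stm}{Lemma}
Let $A$ be nowhere scattered with $N$-amplified comparison. For $c'\ll c$ in $\Cu(A)$ and $\epsilon>0$ there is $z\in\Cu(A)$ with
\[
Nz\le c\qquad\text{and}\qquad\rk{c'}\le8N^6\,\rk z+\epsilon\rk c.
\]
\end{stm}
\begin{pf}
Assume that $c$ is the class of a strictly positive element of $A$. Put $k=N^2$ and $m=2N^3$. Take $t_i'\ll t_i$, $\alpha'$ and $\alpha$ from Lemma~\ref{local}, with $\epsilon/2$ in place of $\epsilon$. We construct $z_0=0,z_1,\dots,z_n$ such that
\begin{equation}\label{eqpack}
Nz_j\le c,\qquad mn\,\rk{z_j}\le\sum_{i\le j}\rk{t_i},\qquad\sum_{i\le j}t_i'\ll2Nmn\,z_j+kN\sum_{i<j}z_i.
\end{equation}

Suppose that $z_0,\dots,z_j$ have been found, with $j<n$. Choose $z'\ll z_j$ such that the last relation in \eqref{eqpack} still holds with $z'$ in place of $z_j$. By (O5) there is $d$ with
\[
Nz'+d\le c\le Nz_j+d.
\]
As $kt_{j+1}\le c$, Lemma~\ref{count} gives $s\le t_{j+1}$ with $ks\le d$ and $t_{j+1}'\ll s+kNz_j$. Choose $s'\ll s$ with $t_{j+1}'\ll s'+kNz_j$. By Corollary~\ref{dense} there is $w$ with
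\[
mn\,\rk w\le\rk s\qquad\text{and}\qquad\rk{s'}\le2mn\,\rk w.
\]
Amplified comparison yields $w\le Ns$ and $s'\le2Nmn\,w$. Put $z_{j+1}=z'+w$. Then $Nz_{j+1}\le Nz'+ks\le c$, and the other two relations in \eqref{eqpack} follow by addition.

Let $z=z_n$. Every $z_j$ satisfies $\rk{z_j}\le\alpha/(km)$. Taking ranks in the last relation of \eqref{eqpack} and multiplying by $k/n$, we get
\[
\alpha'\le2Nmk\,\rk z+\frac{kN}m\alpha=4N^6\,\rk z+\frac12\alpha.
\]
At a tracial state all terms are finite and $\alpha\le\alpha'+\epsilon/2$. There we conclude that $\alpha'\le8N^6\rk z+\epsilon/2$, and hence $\rk{c'}\le8N^6\rk z+\epsilon$. By \ref{reduce} this suffices.
\end{pf}

\pp\label{strong}
The error term $\epsilon\rk c$ is harmless only at traces which are not too large on $c$. The Global Glimm Property takes care of the others.

\smallskip\noindent\begin{stm}{Proposition}
Let $A$ be nowhere scattered with $N$-amplified comparison and the Global Glimm Property, and put $L=16N^7$. Then $x\le y$ in $\Cu(A)$ whenever $L\rk x\le\rk y$.
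\end{stm}
\begin{pf}
We first show that for $y'\ll y$ there is $w$ with
\begin{equation}\label{eqw}
Nw\le y\qquad\text{and}\qquad\rk{y'}\le16N^6\,\rk w.
\end{equation}
Choose $y_1$ with $y'\ll y_1\ll y$. By the Global Glimm Property there is $q$ with $2Nq\le y$ and $y_1\ll\infty q$. Choose $q'\ll q_1\ll q$ and $l\ge1$ with $y_1\le lq'$. Applying (O5) to $Nq_1+Nq\le y$, we find $d$ with
\[
Nq'+d\le y\le Nq_1+d\qquad\text{and}\qquad Nq_1\le d.
\]
In particular $y_1\le2d$. Lemma~\ref{components} gives $c\le d$ with $c\le2y_1$ and $y'\ll2c$. Choose $c'\ll c$ with $y'\le2c'$. Note that $\rk c\le2l\,\rk{q'}$. Lemma~\ref{pack}, with $\epsilon=1/(2l)$, therefore gives $z$ with $Nz\le c$ and $\rk{c'}\le8N^6\rk z+\rk{q'}$. Then $w=z+q'$ satisfies \eqref{eqw}.

Now let $L\rk x\le\rk y$ and $x'\ll x$. Amplified comparison gives $Lx\le Ny$, so $Lx'\le Ny'$ for some $y'\ll y$. With $w$ as in \eqref{eqw} we have $\rk{x'}\le\rk w$, and so $x'\le Nw\le y$. Take the supremum over $x'$.
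\end{pf}

\section{The Global Glimm Problem}\label{sec-example}

\noindent
We now show that comparison cannot be omitted from Theorem~\ref{GGP}. Continuous fields of CAR algebras which are not $\Zh$-stable were found in \cite{HRW}. Our field is built from twisted matrix bundles. Its dimension grows like the square of the matrix size, the rate which also appears in \cite{Toms}. The characteristic class computation is familiar from Borsuk--Ulam theorems for products of spheres and from equipartition problems; see \cite{FH} and \cite{MVZ}.

\pp\label{example}\begin{stm}{Theorem}
There is a separable, unital, nuclear $\Cs$-algebra $B$ whose primitive quotients are all isomorphic to $M_{2^\infty}$, and which does not contain two orthogonal full positive elements. In particular, $B$ is nowhere scattered but has no full square-zero element, so it fails the Global Glimm Property.
\end{stm}
\begin{pf}
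For $j\ge1$ let $S_j$ be the sphere of dimension $2^{j-1}$, and let $X_j=S_j/\{\pm1\}$ be the corresponding real projective space. Put
\[
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\sigma'=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
The involutions $\operatorname{Ad}\sigma$ and $\operatorname{Ad}\sigma'$ of $M_2$ commute. Let $B_i$ consist of the continuous functions $f\colon S_{2i-1}\times S_{2i}\to M_2$ with
\[
f(-\xi,\zeta)=\sigma f(\xi,\zeta)\sigma,\qquad f(\xi,-\zeta)=\sigma'f(\xi,\zeta)\sigma'.
\]
This is the section algebra of a locally trivial $M_2$-bundle over $X_{2i-1}\times X_{2i}$. Set
\[
B=\bigotimes_{i\ge1}B_i\subset C\Bigl(\prod_{j\ge1}S_j,\,M_{2^\infty}\Bigr).
\]
Then $B$ is separable, unital and nuclear, and every point evaluation maps $B$ onto $M_{2^\infty}$. An irreducible representation of $B$ is scalar on the centre of each $B_i$, so it factors through a point evaluation. Hence all primitive quotients are isomorphic to $M_{2^\infty}$, and $B$ is nowhere scattered.

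We claim that every self-adjoint $h\in B_1\otimes\dots\otimes B_n$ takes a scalar value at some point. The self-adjoint matrices $1,\sigma,\sigma',i\sigma\sigma'$ are joint eigenvectors of $\operatorname{Ad}\sigma$ and $\operatorname{Ad}\sigma'$, and they realize each character of $(\mathbb Z/2)^2$ once. Their $n$-fold tensor products form a real basis of the self-adjoint part of $M_{2^n}$, and they realize each character of $(\mathbb Z/2)^{2n}$ once. So the traceless part of $h$ is a section of the real vector bundle
\[
E=\bigoplus_{0\ne c\in(\mathbb Z/2)^{2n}}L_c\qquad\text{over }X_1\times\dots\times X_{2n},
\]
where $L_c$ is the line bundle associated with the character $c$. The mod $2$ cohomology ring of the base is
\[
(\mathbb Z/2)[t_1,\dots,t_{2n}]\big/\bigl(t_j^{2^{j-1}+1}:1\le j\le2n\bigr),
\]
and $w_1(L_c)=\sum_jc_jt_j$. The top Stiefel--Whitney class of $E$ is the product of all these nonzero linear forms.

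Group the factors by the largest index $j$ with $c_j\ne0$. The $j$th group has $2^{j-1}$ factors, each equal to $t_j$ plus a combination of $t_1,\dots,t_{j-1}$. By induction on $j$, the product of the first $j$ groups is
\[
\mu_j=t_1\,t_2^{2}\,t_3^4\cdots t_j^{2^{j-1}},
\]
since $\mu_{j-1}$ is annihilated by $t_1,\dots,t_{j-1}$. Thus the top class of $E$ is $\mu_{2n}\ne0$, and every section of $E$ has a zero. This proves the claim.

Suppose that $y,z\in B_+$ are orthogonal and full. As $B$ is unital, there is $\delta>0$ with $\|y(\xi)\|,\|z(\xi)\|\ge\delta$ at all points $\xi$. Then $(y-z)(\xi)$ has distance at least $\delta$ from the scalars, for every $\xi$. A self-adjoint $h\in B_1\otimes\dots\otimes B_n$ with $\|h-(y-z)\|<\delta$ is therefore nowhere scalar, contradicting the claim. Finally, a full square-zero element $x$ would give the orthogonal full elements $x^*x$ and $xx^*$.
\end{pf}

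\section{The main result and its consequences}\label{sec-main}

\noindent
It remains to put the pieces together. We begin with pureness, for which separability and nuclearity play no role.

\pp\label{pure}\begin{stm}{Theorem}
Let $A$ be a nowhere scattered $\Cs$-algebra with amplified comparison. Suppose that $A$ is exact, or is simple, or has strict comparison by traces. Then $A$ is pure.
\end{stm}
\begin{pf}
In each case $A$ has the Global Glimm Property. For exact $A$ this is Theorem~\ref{GGP}, and for simple $A$ it is Glimm's lemma. Suppose that $A$ has strict comparison by traces, and let $C\subset\supp x$ be compact. Proposition~\ref{small} gives $y$, full on $C$, with $4\rk y\le\rk x$. Then $2y\le x$, and \ref{cu}(a) provides the required square-zero element.

Let $L$ be as in Proposition~\ref{strong}. If $(j+1)x\le jy_i$ for $i=1,\dots,L$, then $L\rk x\le\sum_i\rk{y_i}$, and so $x\le\sum_iy_i$. Thus $A$ has $(L-1)$-comparison. Given $x'\ll x$ and $k\ge1$, Corollary~\ref{dense} provides $y$ with
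\[
\frac1{2Lk}\,\rk{x'}\le\rk y\le\frac1{Lk}\,\rk x.
\]
Proposition~\ref{strong} gives $ky\le x$ and $x'\le2L^2ky$. Thus $A$ is $(2L^2-1)$-almost divisible, and it is pure by Theorem~\ref{quoted}(ii).
\end{pf}

\pp\label{main}\begin{stm}{Theorem}
Let $A$ be a separable, nuclear, nowhere scattered $\Cs$-algebra. Suppose that $A$ has $m$-comparison for some $m$ or, more generally, amplified comparison. Then $A$ is $\Zh$-stable.
\end{stm}
\begin{pf}
By Proposition~\ref{mcomp} and Theorem~\ref{pure}, $A$ is pure. Being exact, it has strict comparison by traces. We check the divisibility hypothesis of Theorem~\ref{quoted}(iii).

Let $k\ge1$, and write $x\in\Cu(A)$ as the supremum of a sequence $x_1\ll x_2\ll\cdots$. Choose numbers
\[
\frac1{k+1}<\alpha_1<\beta_1<\alpha_2<\beta_2<\dots<\frac1k.
\]
By Corollary~\ref{dense} there are $u_n$ with $\alpha_n\rk{x_n}\le\rk{u_n}\le\beta_n\rk{x_{n+1}}$. Strict comparison by traces gives
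\[
u_n\le u_{n+1},\qquad ku_n\le x,\qquad x_n\le(k+1)u_n.
\]
Hence $u=\sup_nu_n$ satisfies $ku\le x\le(k+1)u$.
\end{pf}

\pp\label{TW}\begin{stm}{Corollary}
For a separable nuclear $\Cs$-algebra $A$, the following are equivalent:
\begin{itemize}
\item[(i)] $A$ is $\Zh$-stable;
\item[(ii)] $A$ is nowhere scattered and has finite nuclear dimension;
\item[(iii)] $A$ is nowhere scattered and has strict comparison;
\item[(iv)] $A$ is nowhere scattered and has $m$-comparison for some $m$;
\item[(v)] $A$ is nowhere scattered and has amplified comparison.
\end{itemize}
\end{stm}
\begin{pf}
A $\Zh$-stable algebra is nowhere scattered, because $\Zh$-stability passes to ideals and quotients and fails for elementary algebras. It has strict comparison by \cite[Theorem~4.5]{Ror} and finite nuclear dimension by \cite{OAI2}. So (i) implies (ii) and (iii). The implication (ii)$\Rightarrow$(iv) is \cite[Theorem~1]{Rob1}, and (iii)$\Rightarrow$(iv) is trivial. Finally, (iv)$\Rightarrow$(v) is Proposition~\ref{mcomp}, and (v)$\Rightarrow$(i) is Theorem~\ref{main}.
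\end{pf}

\pp
Proposition~\ref{mcomp} and Theorem~\ref{pure} also give a dimension reduction for comparison which needs no divisibility assumption.

\smallskip\noindent\begin{stm}{Corollary}
An exact, nowhere scattered $\Cs$-algebra with $m$-comparison for some $m$ has strict comparison.
\end{stm}

\pp\textsc{Remarks:}
(i) Locally finite nuclear dimension implies nuclearity, and strong tracial $m$-comparison implies $m$-comparison \cite{Win}. So Theorem~\ref{main} contains the main theorem of \cite{Win}, with simplicity, unitality and the divisibility hypothesis replaced by the necessary condition of being nowhere scattered.

(ii) Nuclearity cannot be weakened to exactness in Theorem~\ref{main}: the algebra $\Cs_r(\mathbb F_2)$ has strict comparison \cite{AGKP} and is not $\Zh$-stable.

(iii) For an algebra whose traces take only the values $0$ and $\infty$, amplified comparison is the weak pure infiniteness of Kirchberg and R{\o}rdam \cite{KR}. In this case Theorem~\ref{pure} recovers the result of \cite{OAI3} that exact weakly purely infinite algebras are purely infinite. We do not know whether exactness can be omitted from Theorem~\ref{GGP}; this would settle that question for all $\Cs$-algebras.

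\begin{thebibliography}{99}

\bibitem{AGKP} T.~Amrutam, D.~Gao, S.~Kunnawalkam Elayavalli, and G.~Patchell, \emph{Strict comparison in reduced group $C^*$-algebras}, Invent. Math. \textbf{242} (2025).

\bibitem{APT} R.~Antoine, F.~Perera, and H.~Thiel, \emph{Tensor products and regularity properties of Cuntz semigroups}, Mem. Amer. Math. Soc. \textbf{251} (2018).

\bibitem{APTV} R.~Antoine, F.~Perera, H.~Thiel, and E.~Vilalta, \emph{Pure $C^*$-algebras}, arXiv:2406.11052.

\bibitem{BK} E.~Blanchard and E.~Kirchberg, \emph{Global Glimm halving for $C^*$-bundles}, J. Operator Theory \textbf{52} (2004), 385--420.

\bibitem{CETWW} J.~Castillejos, S.~Evington, A.~Tikuisis, S.~White, and W.~Winter, \emph{Nuclear dimension of simple $C^*$-algebras}, Invent. Math. \textbf{224} (2021), 245--290.

\bibitem{Choi} M.-D.~Choi, \emph{The full $C^*$-algebra of the free group on two generators}, Pacific J. Math. \textbf{87} (1980), 41--48.

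\bibitem{CP} J.~Cuntz and G.~K.~Pedersen, \emph{Equivalence and traces on $C^*$-algebras}, J. Funct. Anal. \textbf{33} (1979), 135--164.

\bibitem{ERS} G.~A.~Elliott, L.~Robert, and L.~Santiago, \emph{The cone of lower semicontinuous traces on a $C^*$-algebra}, Amer. J. Math. \textbf{133} (2011), 969--1005.

\bibitem{ER} G.~A.~Elliott and M.~R{\o}rdam, \emph{Perturbation of Hausdorff moment sequences, and an application to $C^*$-algebras of real rank zero}, Abel Symposia \textbf{1} (2006), 97--115.

\bibitem{EHSSTW} S.~Evington, S.~Hua, C.~Schafhauser, A.~Seth, A.~Tikuisis, and S.~White, \emph{Regular simple nuclear $C^*$-algebras}, arXiv:2610.09390.

\bibitem{FH} E.~Fadell and S.~Husseini, \emph{An ideal-valued cohomological index theory with applications to Borsuk--Ulam and Bourgin--Yang theorems}, Ergodic Theory Dynam. Systems \textbf{8}$^*$ (1988), 73--85.

\bibitem{HRW} I.~Hirshberg, M.~R{\o}rdam, and W.~Winter, \emph{$C_0(X)$-algebras, stability and strongly self-absorbing $C^*$-algebras}, Math. Ann. \textbf{339} (2007), 695--732.

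\bibitem{KR} E.~Kirchberg and M.~R{\o}rdam, \emph{Infinite non-simple $C^*$-algebras: absorbing the Cuntz algebra $\mathcal O_\infty$}, Adv. Math. \textbf{167} (2002), 195--264.

\bibitem{MVZ} P.~Mani-Levitska, S.~Vre\'cica, and R.~\v{Z}ivaljevi\'c, \emph{Topology and combinatorics of partitions of masses by hyperplanes}, Adv. Math. \textbf{207} (2006), 266--296.

\bibitem{MS} H.~Matui and Y.~Sato, \emph{Strict comparison and $\mathcal Z$-absorption of nuclear $C^*$-algebras}, Acta Math. \textbf{209} (2012), 179--196.

\bibitem{OAI1} OpenAI, \emph{Cuntz comparison and Jiang--Su absorption}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OAI2} OpenAI, \emph{Nuclear dimension and Jiang--Su stability without elementary subquotients}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OAI3} OpenAI, \emph{Weak pure infiniteness and $\mathcal O_\infty$ absorption}, preprint, September 2026, \texttt{github.com/openai/math}.

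\bibitem{Ped} G.~K.~Pedersen, \emph{$C^*$-algebras and their automorphism groups}, Academic Press, London, 1979.

\bibitem{Rob1} L.~Robert, \emph{Nuclear dimension and $n$-comparison}, M\"unster J. Math. \textbf{4} (2011), 65--71.

\bibitem{Rob2} L.~Robert, \emph{The cone of functionals on the Cuntz semigroup}, Math. Scand. \textbf{113} (2013), 161--186.

\bibitem{RR} L.~Robert and M.~R{\o}rdam, \emph{Divisibility properties for $C^*$-algebras}, Proc. London Math. Soc. \textbf{106} (2013), 1330--1370.

\bibitem{RT} L.~Robert and A.~Tikuisis, \emph{Nuclear dimension and $\mathcal Z$-stability of non-simple $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{369} (2017), 4631--4670.

\bibitem{Ror} M.~R{\o}rdam, \emph{The stable and the real rank of $\mathcal Z$-absorbing $C^*$-algebras}, Internat. J. Math. \textbf{15} (2004), 1065--1084.

\bibitem{STW} C.~Schafhauser, A.~Tikuisis, and S.~White, \emph{Nuclear $C^*$-algebras: 99 problems}, arXiv:2506.10902.

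\bibitem{Thi} H.~Thiel, \emph{Ranks of operators and pureness of $C^*$-algebras}, arXiv:2610.06761.

\bibitem{TV1} H.~Thiel and E.~Vilalta, \emph{Nowhere scattered $C^*$-algebras}, J. Noncommut. Geom. \textbf{18} (2024), 231--263.

\bibitem{TV2} H.~Thiel and E.~Vilalta, \emph{The Global Glimm Property}, Trans. Amer. Math. Soc. \textbf{376} (2023), 4713--4744.

\bibitem{Toms} A.~S.~Toms, \emph{Schubert calculus and uniform property $\Gamma$}, arXiv:2606.12188.

\bibitem{Vil} E.~Vilalta, \emph{An introduction to the Global Glimm Problem}, arXiv:2512.13334.

\bibitem{Was} S.~Wassermann, \emph{On tensor products of certain group $C^*$-algebras}, J. Funct. Anal. \textbf{23} (1976), 239--254.

\bibitem{Win} W.~Winter, \emph{Nuclear dimension and $\mathcal Z$-stability of pure $C^*$-algebras}, Invent. Math. \textbf{187} (2012), 259--342.

\bibitem{WZ} W.~Winter and J.~Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. \textbf{2} (2009), 311--324.

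\end{thebibliography}

\end{document}
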